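# A complete dichotomy for counting small induced subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a graph property Φ, the problem #IndSub(Φ) asks, given a graph G and a parameter k, how many k-vertex induced subgraphs of G satisfy Φ. We classify this problem for every computable Φ. Call a pair of vertices of a graph *pivotal* if flipping its adjacency changes the value of Φ. If the pivotal pairs of every graph can be covered by a bounded number of vertices, then #IndSub(Φ) is fixed-parameter tractable. Otherwise it is #W[1]-hard. This completes the classification begun by Jerrum and Meeks and proves the vertex-cover conjecture of Curticapean, Döring and Neuen.

The main step is a theorem about Boolean functions. If all monomials of a graph property have edge density at most d in every subgraph, then all of them have vertex covers of size $2^{O(d)}$. The exponential dependence is necessary. We also give counterexamples to the dichotomy that Roth, Schmitt and Wellnitz conjectured for k-edge subgraphs.

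## 1. Introduction

Graphs are finite and simple. A *graph property* is an isomorphism-invariant map Φ from graphs to {0,1}, and $\Phi_k$ is its restriction to graphs on $[k]=\{1,\dots,k\}$. The problem #IndSub(Φ), parameterized by k, is to compute

$$\mathrm{Ind}(\Phi,k,G)=\sum_{X\subseteq V(G),\ |X|=k}\Phi(G[X]).$$

Hardness is under parameterized Turing reductions.

### Previous results

Jerrum and Meeks [12] introduced the problem and proved hardness for connectivity. Curticapean, Dell and Marx [3] showed that it is always either fixed-parameter tractable (FPT) or #W[1]-hard. Their criterion depends on cancellations in an expansion into homomorphism counts, and it does not say which properties lie on which side.

Explicit hardness theorems followed for many classes. These include the nontrivial monotone [16], hereditary [10] and edge-monotone [8, 9] properties, and the classes treated algebraically in [7] and by Fourier analysis in [6]. It was conjectured that #IndSub(Φ) is hard whenever $\Phi_k$ is non-constant for infinitely many k.

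Curticapean, Döring and Neuen [4] refuted this by counting induced "scorpions" in polynomial time, and they proposed a replacement. Write $\Phi_k$ as a multilinear polynomial in its edge variables:

$$\Phi_k(x)=\sum_H a_H\prod_{e\in H}x_e,\qquad a_H=\sum_{S\subseteq H}(-1)^{|H\setminus S|}\,\Phi_k(S).$$

Here graphs on [k] are identified with their edge sets. The coefficient $a_H$ is known as the alternating enumerator. We call H a *monomial* if $a_H\neq0$.

The problem is known to be FPT if the monomials have bounded vertex-cover number, and hard if they have unbounded treewidth (see [4, 6, 7]). The conjecture of [4] is that unbounded vertex-cover number already implies hardness. This is false for weighted counts: as noted in [4], partial determinants are easy although their monomials have large vertex covers.

In 2026, Curticapean and Liu [5] proved hardness for asymmetry, which had escaped all the general methods. They recorded that a full classification with an easily checkable criterion remained open.

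### New results

Write $G\oplus uv$ for the graph obtained from G by flipping the adjacency of u and v. The pair uv is *pivotal in G* if $\Phi(G\oplus uv)\ne\Phi(G)$. A *pivotal matching* is a set of pairwise disjoint pairs that are all pivotal in the same graph.

**Theorem 1.** *Let Φ be a computable graph property.*

1. *If the pivotal matchings of Φ have bounded size, then #IndSub(Φ) is FPT. If in addition Φ is decidable in polynomial time, then #IndSub(Φ) is solvable in polynomial time.*
2. *Otherwise #IndSub(Φ) is #W[1]-hard.*

The criterion involves no sums or cancellations. For example, connectivity is hard because every edge of a path is pivotal, and Hamiltonicity is hard because every edge of a cycle is pivotal.

Call a graph *d-sparse* if each of its subgraphs with v vertices has at most dv edges. For a function f on graphs with vertex set [k], let

- $d(f)$ be the least integer $d\ge1$ such that all monomials of f are d-sparse;
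- $\tau(f)$ be the largest vertex-cover number of a monomial of f, or 0 if f = 0;
- $\mu(f)$ be the largest size of a pivotal matching of f.

Clearly $d(f)\le\max(1,\tau(f))$. Our main technical result shows that each of these three quantities bounds the other two, independently of k.

**Theorem 2.** *Let f be an isomorphism-invariant {0,1}-valued function on graphs with vertex set [k], and let $d=d(f)$. Then*

$$\tau(f)\le 11\,(2d+1)^2\,2^{12d},\tag{1}$$

$$\tau(f)\le2\mu(f)^2\quad\text{and}\quad\mu(f)\le2\tau(f)^2.\tag{2}$$

Inequality (1) says that no property lies between the known easy case and the known hard case. It therefore proves the conjecture of [4]. Inequalities (2) turn the resulting classification into Theorem 1.

The idea behind (1) is as follows. A Boolean function of degree Δ has only $2^{O(\Delta)}$ monomials. Suppose that some monomial of f has no small vertex cover. We find a large set U of vertices and a restriction of f that has degree $O(d|U|)$ and is still invariant under all permutations of U. Permuting U then produces $|U|^{\Omega(|U|)}$ monomials, which is too many.

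Section 6 extends Theorem 1 to parameters with boundedly many values. It also gives short derivations of the #W[1]-hardness results of [5, 8, 10], though not of their quantitative lower bounds. Section 7 shows that the exponential in (1) is necessary. Section 8 treats the edge-subgraph problem of Roth, Schmitt and Wellnitz [17]. None of our results uses the Exponential Time Hypothesis.

## 2. Preliminaries

Every function $g:\{0,1\}^N\to\mathbb Q$ has a unique multilinear polynomial, and $\deg g$ is its degree. The function is *Boolean* if its values lie in {0,1}. Its *sensitivity* $s(g)$ is the maximum, over all inputs, of the number of coordinates whose individual flip changes the value. Let $\mathrm{Sub}(H,G)$ be the number of subgraphs of G isomorphic to H.

We use three published results.

- **(A)** Every Boolean g satisfies $\deg g\le s(g)^2$ (Huang [11]) and $s(g)\le2(\deg g)^2$ (Nisan and Szegedy [14]).
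- **(B)** There is a constant C such that, for $t\ge2$, every graph with $v\ge1$ vertices and at least $Ct\sqrt{\log t}\cdot v$ edges has a $K_t$ minor (Kostochka [13], Thomason [18]).
- **(C)** For each fixed c, given graphs H and G such that H has a vertex cover of size at most c, one can compute $\mathrm{Sub}(H,G)$ in polynomial time (see Curticapean and Marx [2]).

The next two lemmas are standard. For the Fourier facts used in the second, see [15].

**Lemma 3.** *Let E be a set of variables of f. Let g arise from f by fixing every variable outside E to 0 or 1.*

1. *Every monomial of g is contained in a monomial of f.*
2. *If H is a monomial of f, the fixed values can be chosen so that $H\cap E$ is a monomial of g.*

*Proof.* Write $f=\sum_{A\subseteq E}q_A(y)\prod_{e\in A}x_e$, where y denotes the variables outside E. The polynomial $q_A$ is nonzero exactly when $A=H\cap E$ for some monomial H of f. A nonzero multilinear polynomial is nonzero at some 0/1 point. Both claims follow. ∎

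**Lemma 4.** *A Boolean function g of degree at most Δ has at most $8^\Delta$ monomials.*

*Proof.* The coefficients of g are integers. Substitute $x_i=(1-z_i)/2$ to obtain the Fourier expansion $g=\sum_{|S|\le\Delta}\hat g(S)\prod_{i\in S}z_i$. Each $\hat g(S)$ is an integer multiple of $2^{-\Delta}$. By Parseval's identity, $\sum_S\hat g(S)^2=\mathbb E[g^2]\le1$. Hence at most $4^\Delta$ Fourier coefficients are nonzero. Substituting back $z_i=1-2x_i$ turns each term into at most $2^\Delta$ monomials. ∎

## 3. Sparse monomials have small vertex covers

In this section f and d are as in Theorem 2. For $U\subseteq[k]$, let $\mathrm{Sym}(U)$ be the group of permutations of [k] that fix every point outside U.

We first bound the orbit of a monomial from above. Combining orbit sizes with Parseval's identity is an idea familiar from Bourgain and Kalai [1]. The point of the following lemma is that the argument can be confined to a chosen set of vertices, so that the bound does not involve k.

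**Lemma 5.** *Let H be a monomial of f. Let $U\subseteq W\subseteq[k]$ be such that every edge of H that meets U lies inside W. Put $\Gamma=\mathrm{Aut}(H)\cap\mathrm{Sym}(U)$. Then*

$$[\mathrm{Sym}(U):\Gamma]\le8^{d|W|}.$$

*Proof.* Let E be the set of all pairs that meet U, and put $H_U=H\cap E$. By Lemma 3, we can fix the variables outside E so that $H_U$ is a monomial of the resulting function. Next, set to 0 every variable in E whose pair is not contained in W. This deletes the monomials containing such a pair and leaves all other coefficients unchanged. Call the resulting Boolean function g. Since $H_U$ lies inside W, it is a monomial of g.

A permutation in $\mathrm{Sym}(U)$ fixes each pair outside E. It also permutes the pairs between U and $[k]\setminus W$, all of which were set to 0. It therefore preserves the partial assignment, so g is invariant under $\mathrm{Sym}(U)$. By uniqueness of the multilinear polynomial, every image of $H_U$ under $\mathrm{Sym}(U)$ is a monomial of g. The stabilizer of $H_U$ is Γ, because the edges of $H\setminus H_U$ are fixed. Thus g has at least $[\mathrm{Sym}(U):\Gamma]$ monomials.

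On the other hand, each monomial of g lies inside W and is a subgraph of a monomial of f. Hence $\deg g\le d|W|$, and Lemma 4 gives the claim. ∎

For the lower bound on the orbit we use Bochert's classical argument from permutation group theory.

**Lemma 6 (Bochert).** *If $|U|=m$ and $\Gamma_0\le\mathrm{Sym}(U)$ contains no 3-cycle, then $[\mathrm{Sym}(U):\Gamma_0]\ge\lceil m/2\rceil!$.*

*Proof.* Call $B\subseteq U$ a base if only the identity of $\Gamma_0$ fixes B pointwise. Let B be a base of minimum size, and suppose that $|B|>m/2$.

Then $U\setminus B$ is not a base, so some $\sigma\neq1$ in $\Gamma_0$ has its support inside B. Choose a point b moved by σ. The set $B\setminus\{b\}$ is not a base either, so some $\rho\ne1$ in $\Gamma_0$ fixes it pointwise. Since B is a base, ρ moves b. The supports of σ and ρ therefore meet exactly in b, and so their commutator is a 3-cycle. This is a contradiction.

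Hence $|B|\le m/2$. The group $\mathrm{Sym}(U\setminus B)$ meets $\Gamma_0$ trivially, so its elements lie in distinct cosets of $\Gamma_0$. ∎

**Proof of (1).** Let H be a monomial of f, and put $D=2d+1$.

*Twin classes.* Call two vertices *twins* if they are equal or if transposing them is an automorphism of H. This is an equivalence relation. Each class is a clique or an independent set, and each vertex outside a class is adjacent to all of it or to none of it. Call a class *large* if it has more than D vertices, and *small* otherwise.

Neither $K_{D+1}$ nor $K_{D,D}$ is d-sparse. So every large class is independent and has at most $D-1$ neighbours. In particular, there are no edges between large classes.

*The choice of U.* Let Y be the set of vertices that have a neighbour in a large class. Let U consist of

- exactly D vertices from each large class, and
- all vertices of small classes that are not in Y.

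Put $W=U\cup Y$ and $m=|U|$. Each large class contributes D vertices to U and fewer than D vertices to Y, so $|W|\le2m$.

The set W contains every small class. The union of the large classes is independent, so W is a vertex cover of H. It remains to bound m, and we may assume $m\ge1$.

No vertex of U has a neighbour in a large class. Hence every edge that meets U lies inside W. Lemma 5 gives

$$[\mathrm{Sym}(U):\Gamma]\le8^{2dm},\qquad\text{where }\Gamma=\mathrm{Aut}(H)\cap\mathrm{Sym}(U).\tag{3}$$

*The orbit is large.* Each twin class meets U in at most D vertices. Choose a colouring $\chi:U\to[D]$ that gives distinct twins distinct colours. Let $\Gamma_0$ be the subgroup of Γ that preserves χ. There are only $D^m$ colourings, so $[\Gamma:\Gamma_0]\le D^m$.

Suppose that a 3-cycle $(u\ v\ w)$ is an automorphism of H. Then u, v and w have the same neighbours outside $\{u,v,w\}$, and they span a triangle or an independent set. So they are twins, and the 3-cycle does not preserve χ. Thus $\Gamma_0$ contains no 3-cycle. By Lemma 6 and (3),

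$$\Big(\frac m{2e}\Big)^{m/2}\le\lceil m/2\rceil!\le[\mathrm{Sym}(U):\Gamma_0]\le D^m\,8^{2dm}.$$

Raising to the power $2/m$ gives $m\le2eD^22^{12d}$. Therefore H has a vertex cover of size $|W|\le4eD^22^{12d}\le11D^22^{12d}$. ∎

## 4. Pivotal matchings

**Proof of (2).** Let H be a monomial of f, and let M be a maximum matching of H. By Lemma 3, we can fix the variables outside M so that the resulting function has degree $|M|$. By (A), this function has an input with at least $\sqrt{|M|}$ sensitive coordinates. These coordinates form a pivotal matching of f, so $|M|\le\mu(f)^2$. The endpoints of M cover H. Hence $\tau(f)\le2\mu(f)^2$.

Conversely, let M be a pivotal matching in a graph G. Fix the variables outside M to their values in G. The resulting function has sensitivity $|M|$. By Lemma 3, each of its monomials is a matching inside a monomial of f, so its degree is at most $\tau(f)$. By (A), $|M|\le2\tau(f)^2$. ∎

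## 5. The algorithm and the reduction

The two propositions in this section follow known arguments [3, 6, 7]. We include proofs for completeness. Both hold for every computable isomorphism-invariant Φ with rational values.

**Proposition 7.** *Suppose that $\tau(\Phi_k)\le c$ for all k. Then $\mathrm{Ind}(\Phi,k,G)$ can be computed in polynomial time from the values of Φ on polynomially many k-vertex graphs.*

*Proof.* We may assume that $k\le|V(G)|$. Let $\mathcal H$ contain one graph from each isomorphism class of k-vertex graphs with vertex-cover number at most c. Evaluate the polynomial of $\Phi_k$ on each k-vertex induced subgraph of G and sum the results. This gives

$$\mathrm{Ind}(\Phi,k,G)=\sum_{H\in\mathcal H}a_H\,\mathrm{Sub}(H,G).\tag{4}$$

A member of $\mathcal H$ is described by the graph on its cover together with the number of remaining vertices having each possible neighbourhood. There are $O\big((k+1)^{2^c}\big)$ such descriptions. Isomorphic duplicates can be detected using (C), so $\mathcal H$ can be listed in polynomial time.

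Taking $G=F\in\mathcal H$ in (4) gives $\Phi(F)=\sum_{H\in\mathcal H}a_H\mathrm{Sub}(H,F)$. When $\mathcal H$ is ordered by number of edges, this linear system is triangular with unit diagonal. By (C), we can set it up and solve it for the coefficients $a_H$ in polynomial time. We then evaluate (4), again using (C). ∎

**Proposition 8.** *Suppose that a monomial of $\Phi_k$ has a $K_t$ minor. Then the number of t-cliques in an n-vertex graph X can be computed from at most $2^{k^2}$ values $\mathrm{Ind}(\Phi,k,\cdot)$ on graphs with at most kn vertices.*

*Proof.* Inside the monomial, choose an edge set J consisting of a spanning tree in each of the t branch sets and one edge between each two branch sets. By Lemma 3, there is a graph R on [k] that shares no edge with J and satisfies

$$\alpha:=\sum_{S\subseteq J}(-1)^{|J\setminus S|}\,\Phi_k(R\cup S)\ne0.$$

Take disjoint sets $V_1,\dots,V_k$, where $V_i$ is a copy of $V(X)$ if i lies in a branch set and is a single vertex otherwise. For $ij\in J$, define a bipartite graph $B_{ij}$ between $V_i$ and $V_j$. If ij is a tree edge, $B_{ij}$ joins copies of the same vertex. Otherwise it joins copies of vertices that are adjacent in X.

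For a transversal $v\in V_1\times\dots\times V_k$, put $Z(v)=\{ij\in J:v_iv_j\in B_{ij}\}$. Then $Z(v)=J$ exactly when v is constant on each branch set and its t values form a clique of X. If X has K cliques of size t, there are $t!\,K$ such transversals.

For $S\subseteq J$, let $G_S$ be the graph on $\bigcup_iV_i$ whose edges are those of $B_{ij}$ for $ij\in S$, together with all pairs between $V_i$ and $V_j$ for $ij\in R$. Then $G_S[v]\cong R\cup(S\cap Z(v))$. Consequently

$$\sum_{S\subseteq J}(-1)^{|J\setminus S|}\,\Phi(G_S[v])=\begin{cases}\alpha&\text{if }Z(v)=J,\\0&\text{otherwise.}\end{cases}$$

In the second case, the terms cancel in pairs when we toggle a fixed element of $J\setminus Z(v)$.

A set of k vertices is a transversal exactly when it meets every $V_i$. Inclusion–exclusion therefore gives

$$\alpha\,t!\,K=\sum_{S\subseteq J}\ \sum_{I\subseteq[k]}(-1)^{|J\setminus S|+k-|I|}\ \mathrm{Ind}\Big(\Phi,k,G_S\Big[\bigcup_{i\in I}V_i\Big]\Big).\qquad∎$$

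**Proof of Theorem 1.** If $\mu(\Phi_k)$ is bounded, then so is $\tau(\Phi_k)$, by (2). Proposition 7 gives both claims of part 1.

If $\mu(\Phi_k)$ is unbounded, then so is $\tau(\Phi_k)$ by (2), and hence so is $d(\Phi_k)$ by (1). By (B), for every t, some monomial of some $\Phi_k$ has a $K_t$ minor. Since Φ is computable, exhaustive search finds suitable k, J, R and α in time depending only on t. Proposition 8 is then a parameterized Turing reduction from counting t-cliques, which is #W[1]-hard. ∎

## 6. Consequences

### Parameters with boundedly many values

For a rational-valued graph parameter, pivotal pairs are defined as before. Döring, Marx and Wellnitz [9] treated edge-monotone parameters with finitely many values. No monotonicity is needed for a dichotomy.

**Corollary 9.** *Theorem 1 holds for every computable isomorphism-invariant Φ with rational values such that each $\Phi_k$ takes at most r values, where r is a constant.*

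*Proof.* Fix k and put $f=\Phi_k$. For each value λ of f, let $f_\lambda$ be the indicator of the event $f=\lambda$. By interpolation, $f_\lambda$ is a polynomial in f of degree less than r. So each monomial of $f_\lambda$ is a union of fewer than r monomials of f, and $d(f_\lambda)\le r\,d(f)$.

Since $f=\sum_\lambda\lambda f_\lambda$, we have $\tau(f)\le\max_\lambda\tau(f_\lambda)$. Directly from the definition, $\mu(f)=\max_\lambda\mu(f_\lambda)$.

Now apply Theorem 2 to each $f_\lambda$. It shows that a bound on $\mu(f)$ gives a bound on $\tau(f)$, and that a bound on $d(f)$ gives a bound on $\mu(f)$. Propositions 7 and 8 complete the proof as before. ∎

Some restriction on the values is necessary, because of the determinant example in [4].

### Closure of the tractable side

We have $\tau(1-f)=\tau(f)$ and $\tau(fg)\le\tau(f)+\tau(g)$. So the properties in part 1 of Theorem 1 are closed under negation, conjunction and disjunction.

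### Two general tests for hardness

To *rewire* a set of vertices is to change adjacencies only on pairs that meet the set.

**Corollary 10.** *A computable property Φ gives a #W[1]-hard problem #IndSub(Φ) in each of the following cases.*

1. *For infinitely many k, Φ distinguishes two vertex-transitive graphs on k vertices.*
2. *For every c, there are a k with $\Phi_k$ non-constant and a k-vertex graph G whose value cannot be changed by rewiring at most c vertices.*

*Proof.* By Theorems 1 and 2, it suffices to show that $\tau(\Phi_k)$ is unbounded. Suppose instead that $\tau(\Phi_k)\le c$ for all k.

(1) We count fixed points of a p-group, as in [7, 17]. Every sufficiently large k has a prime p whose largest power q dividing k exceeds 2c and exceeds 1. Let G be a vertex-transitive graph on [k], and let P be a Sylow p-subgroup of $\mathrm{Aut}(G)$. A vertex stabilizer has index k in $\mathrm{Aut}(G)$, so its p-subgroups have order at most $|P|/q$. Hence every P-orbit of vertices has size at least q.

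Let H be a P-invariant graph with an edge uv, and let T be a vertex cover of H. For uniformly random $\sigma\in P$,

$$1\le\Pr[\sigma u\in T]+\Pr[\sigma v\in T]\le2|T|/q.$$

So $|T|>c$, and H is not a monomial.

In the sum $\Phi(G)=\sum_{H\subseteq G}a_H$, the nonempty monomials therefore fall into P-orbits of size divisible by p. The coefficients are integers and are constant on orbits. Thus $\Phi(G)\equiv a_\emptyset\pmod p$. Both sides lie in {0,1}, so they are equal. All vertex-transitive graphs on k vertices then have the same value, a contradiction.

(2) Take k and G as in the hypothesis, and consider the function $Z\mapsto\Phi(G\oplus Z)$, where $G\oplus Z$ is the symmetric difference. Its polynomial arises by substituting $1-x_e$ for $x_e$ at each edge e of G. Its monomials are therefore subgraphs of monomials of $\Phi_k$.

The function is non-constant, so it has an inclusion-minimal nonempty monomial Z. Then $\Phi(G\oplus Z)\ne\Phi(G)$, although Z has a vertex cover of size at most c. This is a contradiction. ∎

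Several earlier hardness theorems are special cases.

- *Edge-monotone properties* [8]. If $\Phi_k$ is non-constant, it distinguishes the complete graph from the edgeless graph, and part 1 applies. Monotonicity plays no further role.
- *Hereditary properties* [10]. Apply part 2 to a graph containing $c+1$ vertex-disjoint induced copies of a forbidden graph.
- *A prescribed automorphism group* [5]. Rewiring c vertices of the edgeless graph leaves a twin class of size at least $(k-c)/2^c$. By part 2, hardness follows for every computable property that has arbitrarily large members and whose k-vertex members have only twin classes of size $o(k)$.

## 7. The exponential bound is necessary

We nest a variant of the scorpions of [4] along a binary tree.

**Proposition 11.** *For every $r\ge1$, there is a property $\Psi_r$ of graphs on $k_r=5\cdot2^r-4$ vertices such that $d(\Psi_r)\le4r$ and $\tau(\Psi_r),\mu(\Psi_r)\ge2^r-1$. The induced subgraphs satisfying $\Psi_r$ in an n-vertex graph can be counted in time $n^{O(r)}$.*

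*Proof.* Let $\Psi_0$ hold for the one-vertex graph, and put $k_0=1$. For $r\ge1$, a *splitting* of a $k_r$-vertex graph G consists of four vertices $w_1,\dots,w_4$ and a partition of the other vertices into sets A and B of size $k_{r-1}$, such that

$$N(w_1)=\{w_2\},\qquad N(w_2)=\{w_1,w_3,w_4\},$$

$$N(w_3)=\{w_2,w_4\}\cup A\cup B,\qquad N(w_4)=\{w_2,w_3\}\cup A.$$

A graph has at most one splitting. Indeed, $w_3$ is the only vertex of degree $k_r-2$, and $w_1$ is its only non-neighbour. These determine $w_2$, $w_4$, A and B in turn.

Let $\Psi_r(G)=1$ if G has a splitting in which both $G[A]$ and $G[B]$ satisfy $\Psi_{r-1}$. By uniqueness,

$$\Psi_r(G)=\sum_{w,A,B}\mathbf 1[(w,A,B)\text{ is a splitting}]\cdot\Psi_{r-1}(G[A])\cdot\Psi_{r-1}(G[B]).$$

The indicator depends only on pairs that meet $\{w_1,\dots,w_4\}$. So deleting four suitable vertices from a monomial of $\Psi_r$ leaves two vertex-disjoint monomials of $\Psi_{r-1}$. By induction, $d(\Psi_r)\le4r$.

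In a graph satisfying $\Psi_r$, the edges $w_1w_2$ of all the nested splittings form a matching M of size $2^r-1$. We claim that deleting any nonempty subset of M destroys the property. If the outermost edge is deleted, a vertex becomes isolated, and there is no splitting. Otherwise the outermost splitting survives, and by induction one of its halves fails.

So the restriction of $\Psi_r$ to M is the AND function. Hence M is a pivotal matching, and by Lemma 3 it lies in a monomial.

To count in a host graph, enumerate the quadruples w with the required internal adjacencies. For each w, the candidates for A and the candidates for B form disjoint sets. Count recursively in these two sets and multiply the results. ∎

This also shows that the reduction is nearly optimal. By Theorem 2, (B) and Proposition 8, a pivotal matching of size μ lets us count cliques of size $\Omega(\log\mu/\sqrt{\log\log\mu})$. By Proposition 11, such a matching is compatible with running time $n^{O(\log\mu)}$.

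## 8. Subgraphs with k edges

Roth, Schmitt and Wellnitz [17] study #EdgeSub(Φ). This problem counts the k-element edge sets of G that form a graph satisfying Φ, with isolated vertices discarded. They show that it is FPT if there is a constant M such that, for every k, either the k-edge graphs satisfying Φ or those violating Φ have matching number at most M. They conjecture #W[1]-hardness in all other cases, and prove it for minor-closed Φ.

The conjecture fails unless FPT = #W[1]. Let Φ hold for a k-edge graph if some vertex has degree greater than $(k+1)/2$. Such a vertex is unique, so the count equals

$$\sum_{v\in V(G)}\ \sum_{(k+1)/2<j\le k}\binom{\deg v}{j}\binom{|E(G)|-\deg v}{k-j}.$$

This is computable in polynomial time. Yet both Φ and its negation contain k-edge graphs with matchings of size $\Omega(k)$.

One might hope to repair the conjecture with an analogue of Theorem 1. Call an edge *essential* if replacing it by a new isolated edge changes Φ. The next example shows that large matchings of essential edges do not imply hardness.

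**Proposition 12.** *There is a property Φ such that #EdgeSub(Φ) is solvable in polynomial time, although there are graphs with arbitrarily large matchings of essential edges.*

*Proof.* Let H have 2j edges. Call a vertex h a *centre* of H if $\deg h=j$ and $H-h$ is a forest in which each component has exactly one vertex outside $N(h)$. Let $\Phi(H)=1$ if H has a centre and has vertex-cover number at least 4. Graphs with an odd number of edges do not satisfy Φ.

Let $L_h$ be the Laplacian of $G-h$. By the principal-minor form of Kirchhoff's matrix-tree theorem, $\det L_h[S,S]$ counts the spanning forests of $G-h$ in which each component has exactly one vertex outside S. Each such forest has $|S|$ edges. So the number of pairs consisting of a 2j-edge subgraph of G and a centre of that subgraph is

$$\sum_{h\in V(G)}\ \sum_{S\subseteq N_G(h),\ |S|=j}\det L_h[S,S].$$

Up to sign, the inner sum is a coefficient of the characteristic polynomial of $L_h[N_G(h),N_G(h)]$. It is therefore computable in polynomial time.

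Two centres would cover all but at most one edge. Hence a graph with vertex-cover number at least 4 has at most one centre. It remains to subtract the contribution of the 2j-edge graphs with vertex-cover number at most 3. There are polynomially many of these, and (C) counts the copies of each.

Finally, take the tree formed by $j\ge4$ paths of length two with a common endpoint h. It satisfies Φ, and its j outer edges form a matching. If one of them is replaced by an isolated edge, h is still the only vertex of degree j, but it is no longer a centre. So all j outer edges are essential. ∎

Thus determinants give tractable {0,1}-valued properties of edge subgraphs, whereas by Theorem 2 the tractable properties of induced subgraphs are all explained by bounded vertex covers. An explicit classification of #EdgeSub(Φ) must account for this difference, and we leave it open.

## References

1. J. Bourgain, G. Kalai. Influences of variables and threshold intervals under group symmetries. *Geom. Funct. Anal.* 7, 1997.
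2. R. Curticapean, D. Marx. Complexity of counting subgraphs: only the boundedness of the vertex-cover number counts. FOCS 2014. arXiv:1407.2929.
3. R. Curticapean, H. Dell, D. Marx. Homomorphisms are a good basis for counting small subgraphs. STOC 2017.
4. R. Curticapean, S. Döring, D. Neuen. Counting small induced subgraphs: scorpions are easy but not trivial. ESA 2025. arXiv:2505.22300.
5. R. Curticapean, M. Liu. Counting small induced subgraphs: hardness of symmetry-based properties. IPEC 2026. arXiv:2606.31803.
6. R. Curticapean, D. Neuen. Counting small induced subgraphs: hardness via Fourier analysis. SODA 2025. arXiv:2407.07051.
7. J. Dörfler, M. Roth, J. Schmitt, P. Wellnitz. Counting induced subgraphs: an algebraic approach to #W[1]-hardness. *Algorithmica*, 2022.
8. S. Döring, D. Marx, P. Wellnitz. Counting small induced subgraphs with edge-monotone properties. STOC 2024. arXiv:2311.08988.
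9. S. Döring, D. Marx, P. Wellnitz. From graph properties to graph parameters: tight bounds for counting on small subgraphs. SODA 2025. arXiv:2407.06801.
10. J. Focke, M. Roth. Counting small induced subgraphs with hereditary properties. STOC 2022. arXiv:2111.02277.
11. H. Huang. Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture. *Ann. of Math.* 190, 2019.
12. M. Jerrum, K. Meeks. The parameterised complexity of counting connected subgraphs and graph motifs. *J. Comput. Syst. Sci.* 81, 2015.
13. A. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. *Combinatorica* 4, 1984.
14. N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. *Comput. Complexity* 4, 1994.
15. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
16. M. Roth, J. Schmitt, P. Wellnitz. Counting small induced subgraphs satisfying monotone properties. FOCS 2020. arXiv:2004.06595.
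17. M. Roth, J. Schmitt, P. Wellnitz. Detecting and counting small subgraphs, and evaluating a parameterized Tutte polynomial: lower bounds via toroidal grids and Cayley graph expanders. ICALP 2021. arXiv:2011.03433.
18. A. Thomason. An extremal function for contractions of graphs. *Math. Proc. Cambridge Philos. Soc.* 95, 1984.
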